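\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{FWlemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\lcm}{\operatorname{lcm}}

\title{A superlinear lower bound for laws of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20E05; Secondary 20B30, 20E26, 20F69, 68R15}
\keywords{Free groups, group laws, symmetric groups, Schreier graphs,
residual finiteness, divisibility function}

\begin{document}
\begin{abstract}
We prove that a nontrivial element of length $\ell$ in a free group lies
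outside some subgroup of index $O(\ell^{8/9}\log^3\ell)$. It follows that
every law of the symmetric group $S_n$ has length at least
$n^{9/8-o(1)}$, whereas earlier bounds were linear in $n$.
The constants do not depend on the number of variables.
\end{abstract}
\maketitle

\section{Introduction}

In 2009, Buskin~\cite{Buskin} proved that a nontrivial element of length
$\ell$ in a free group lies outside some subgroup of index at most
$\ell/2+2$. A nontrivial word belongs to all subgroups of index at most $n$
exactly when it is a \emph{law} of the symmetric group $S_n$, that is, when
all its values in $S_n$ are trivial. Hence every law of $S_n$ has length at
least $2n-O(1)$.

The known laws are much longer. Bogopolski
asked~\cite[Problem~15.35]{Kourovka} whether index $O(\log\ell)$ always
suffices. This was disproved in~\cite{BM} and~\cite{GV}, and Kozma and
Thom~\cite{KT} constructed laws of $S_n$ of length
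$\exp(O(\log^4n\log\log n))$. For the special words $uv^{-1}$ with $u$ and
$v$ positive, Robson~\cite{Robson96} showed that index $O(\sqrt\ell)$
suffices.

For arbitrary words, it has to our knowledge remained open whether the
linear bound can be improved by more than a constant factor;
see~\cite{KT,Eberhard} for discussions of the known bounds.

We improve it by a power. Lengths refer to a fixed free basis, and all
implied constants are absolute.

\begin{theorem}\label{thm:main}
There are constants $C,c>0$ with the following property. If $F$ is a free
group of any rank and $w\in F$ has length $\ell\ge2$, then there is a
subgroup $H\le F$ such that
\[
w\notin H\qquad\text{and}\qquad [F:H]\le C\ell^{8/9}\log^3\ell.
\]
Every law of $S_n$, $n\ge2$, has length at least $cn^{9/8}(\log n)^{-27/8}$.
\end{theorem}

The proof builds on the counting argument in Tursunbaev's one-sided
Auslander--Lyndon theorem~\cite[Lemma~2.1]{Tursunbaev}: among the paths with
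a given label in a Schreier graph, at most one crosses a given edge at a
given step. We use this count to route many long subwords of $w$ through
one small graph, with separate entrances and exits. As in Robson's work on
separating words~\cite{Robson89}, periodic and aperiodic subwords are
treated differently, and we use the fact that occurrences of an aperiodic
word are far apart.

\section{Paths in Schreier graphs}

Let $F$ have a finite free basis $X$. Our graphs have oriented edges labeled
by elements of $X$; loops and multiple edges are allowed. An edge labeled by
$x$ reads $x$ when traversed forwards and $x^{-1}$ when traversed backwards.
A graph is \emph{folded} if, for each vertex $v$ and each $s\in X^{\pm1}$,
at most one edge can be traversed from $v$ so as to read $s$. The Schreier
graph of a right action of $F$, which has an edge from $v$ to $vx$ for all
$v$ and all $x\in X$, is folded. A path is \emph{simple} if it visits no
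vertex twice.

The next lemma is the standard completion argument of Hall~\cite{Hall} and
Stallings~\cite{Stallings}.

\begin{lemma}\label{lem:hall}
If $w$ labels a path with distinct endpoints in a folded graph with $M$
vertices, then $w$ lies outside a subgroup of $F$ of index at most $M$.
\end{lemma}

\begin{proof}
For each $x\in X$, the edges labeled by $x$ define a partial injection of
the vertex set. Extend it to a permutation. In the resulting action of $F$,
the stabilizer of the initial vertex of the path does not contain $w$.
\end{proof}

Let $u=s_1\cdots s_L$, where $s_j\in X^{\pm1}$. In a Schreier graph, write
$\pi_v$ for the path labeled by $u$ that starts at $v$. The following count
is taken from the proof of~\cite[Lemma~2.1]{Tursunbaev}.

\begin{lemma}\label{lem:count}
For each vertex $z$ and each $j$ with $0\le j\le L$, exactly one path
$\pi_v$ is at $z$ after $j$ steps. Each edge lies on $\pi_v$ for at most $L$
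vertices $v$.
\end{lemma}

\begin{proof}
The first condition means that $v=z(s_1\cdots s_j)^{-1}$. If $\pi_v$ crosses
an edge $e$ at step $j$, then $s_j$ prescribes the direction of the crossing,
and hence the position of $\pi_v$ after $j-1$ steps. So $e$ and $j$
determine $v$.
\end{proof}

Now suppose that some edges of the graph are marked, and that
$A,B\subseteq\{1,\dots,L\}$ are disjoint. Call a vertex $v$ \emph{good} for
$(u,A,B)$ if $\pi_v$ is simple and has exactly two marked edges, one crossed
at a step in $A$ and the other at a step in $B$.

\begin{lemma}\label{lem:good}
Let $u$ be a reduced word of length $L$, and let
$A,B\subseteq\{1,\dots,L\}$ be disjoint sets of size $K$, where $K^2\ge L$.
Let the elements of $X$ act by independent uniformly random permutations on
$N=300L^2$ points, and mark each edge of the Schreier graph independently
with probability $1/L$. Then, with probability at least $1/2$, at least
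$25K^2$ vertices are good for $(u,A,B)$.
\end{lemma}

\begin{proof}
Fix $v$ and reveal the permutations along $\pi_v$, as in~\cite{BS}. Suppose
that the first $j-1$ steps form a simple path. Since $u$ is reduced, the
edge needed for step $j$ has not yet been revealed. Its other end is
uniformly distributed on a set of at least $N-j+1$ vertices, so it is one of
the $j$ vertices already visited with probability at most $j/(N-j+1)$.
Hence $\pi_v$ fails to be simple with probability at most $2L^2/N=1/150$.
By Markov's inequality, with probability at least $74/75$ the path $\pi_v$
is simple for at least $N/2$ vertices $v$.

Fix an action with this property, and let $Z$ be the number of good
vertices. If $\pi_v$ is simple, then $v$ is good with probability
\[
\frac{K^2}{L^2}\Bigl(1-\frac1L\Bigr)^{L-2}\ge\frac{K^2}{3L^2}.
\]
Thus $\E Z\ge50K^2$.

If $\pi_v$ and $\pi_{v'}$ have no common edge, then the events that $v$ and
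$v'$ are good are independent. By Lemma~\ref{lem:count}, for a given $v$
there are at most $L^2$ vertices $v'$ for which the two paths have a common
edge. Condition on a marking of $\pi_v$ that makes $v$ good. By
Lemma~\ref{lem:count} again, at most $2L$ paths $\pi_{v'}$ contain one of
the two marked edges of $\pi_v$. Any other vertex $v'$ can be good only if,
for some $(a,b)\in A\times B$, the steps $a$ and $b$ of $\pi_{v'}$ cross two
distinct marked edges outside $\pi_v$. This has conditional probability at
most $K^2/L^2$. Therefore,
\[
\Var Z\le(2L+K^2)\,\E Z\le3K^2\,\E Z.
\]
By Chebyshev's inequality, the probability that $Z<\frac12\E Z$ is at most
$12K^2/\E Z<1/4$. Since $\frac{74}{75}\cdot\frac34>\frac12$, the lemma
follows.
\end{proof}

\section{Periodic subwords}

From now on, $w=s_1\cdots s_\ell$ is a reduced word with $\ell\ge2^{18}$.
Set
\begin{equation}\label{eq:parameters}
\begin{gathered}
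q=\lceil\ell^{1/9}\rceil,\qquad h=\lceil10\log_2\ell\rceil,\\
P=q^2,\qquad \Lambda=hq^2,\qquad K=hq^3,\qquad L=hq^4,\qquad k=K/P=hq.
\end{gathered}
\end{equation}
We call the integers $1,\dots,\ell$ \emph{steps}. An interval of steps is
identified with the corresponding segment of the geodesic $[1,w]$ in the
Cayley tree of $F$, and its length is the number of its steps.

An interval $I$ has \emph{period} $p\ge1$ if $s_t=s_{t+p}$ whenever
$t,t+p\in I$. It is \emph{periodic} if it has a period $p\le P$. A
\emph{run} is a maximal periodic interval of length at least $\Lambda$.
Every periodic interval of length at least $\Lambda$ is contained in a run.

Let $I$ be a run with least period $p$. Continue its label with period $p$
in both directions. The resulting infinite word is reduced, because each
pair of consecutive letters in it already occurs in $I$. It therefore
defines a line $Y_I$ in the Cayley tree that contains $I$. By the
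maximality of $I$,
\begin{equation}\label{eq:line}
Y_I\cap[1,w]=I.
\end{equation}

\begin{FWlemma}[{Fine--Wilf~\cite[Theorem~1]{FW}}]
Two periodic sequences with periods $p$ and $p'$ that agree in
$p+p'-\gcd(p,p')$ consecutive places agree everywhere.
\end{FWlemma}

\begin{lemma}\label{lem:overlap}
If $I$ and $J$ are distinct runs, then every vertex of $Y_I\cap Y_J$ is at
distance less than $2P$ from an endpoint of $I$. In particular, only the
first $2P$ and the last $2P$ steps of a run can belong to other runs, and no
step belongs to three runs.
\end{lemma}

\begin{proof}
If the two lines shared $2P$ edges, then, orienting them in the same way
along these edges, we would obtain $Y_I=Y_J$ from the Fine--Wilf lemma. This
would give $I=J$ by~\eqref{eq:line}. So $Y_I\cap Y_J$ is empty or is a
segment of length less than $2P$.

In the latter case the subtrees $Y_I$, $Y_J$ and $[1,w]$ meet pairwise, so
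they have a common vertex. Hence $I$ meets $J$. Since $J\not\subseteq I$,
the segment $J$ contains an endpoint of $I$, and this endpoint lies in
$Y_I\cap Y_J$. This proves the first two assertions. If three runs had a
common step, one of them would be covered by the other two, which is
impossible because $\Lambda>4P$.
\end{proof}

\begin{lemma}\label{lem:wind}
Let $U$ be a nonempty interval, let $\mathcal I$ be a set of runs contained
in $U$, and let $f$ be the number of steps of $U$ that lie in no member of
$\mathcal I$. Then the label of $U$ is read along a path with distinct
endpoints in a folded graph with at most
\[
f+1+\Lambda|\mathcal I|
\]
vertices. If the first (respectively, last) step of $U$ lies in no member of
$\mathcal I$, then the initial (respectively, terminal) vertex of this path
has degree one.
\end{lemma}

\begin{proof}
Let $I\in\mathcal I$ have least period $p$. We first find a multiple
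$\lambda_I$ of $p$ such that
\begin{equation}\label{eq:lambda}
4P<\lambda_I\le\Lambda,
\qquad
\bigl||I|-m\lambda_I\bigr|>4P\quad\text{for all }m\in\mathbb Z.
\end{equation}
Take a multiple $p'$ of $p$ with $8P<p'\le9P$. At most one multiple of $p'$
is within $4P$ of $|I|$. If there is none, set $\lambda_I=p'$. Otherwise
write it as $dp'$, where $1\le d\le\ell$, and set $\lambda_I=jp'$, where $j$
is the least positive integer that does not divide $d$. We have
$\lcm(1,\dots,m)\ge2^{m-1}$ for all $m\ge1$ (see~\cite{Nair} for $m\ge7$;
the other cases are immediate). Hence $j\le\log_2\ell+2$, and
$\lambda_I\le9P(\log_2\ell+2)\le\Lambda$. This proves~\eqref{eq:lambda}.

Let $T$ be the union of the segment $U$ and the lines $Y_I$,
$I\in\mathcal I$. It is a subtree of the Cayley tree. On each $Y_I$, the
shift by $\lambda_I$ preserves labels. Identify the vertices, and the edges,
that lie in the same orbit of one of these shifts. Each line contributes at
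most $\Lambda$ vertices to the quotient graph, and at most $f+1$ vertices of
$T$ lie on none of the lines. It remains to check the other properties of
the quotient.

Call a vertex of $T$ \emph{ordinary} if, for some $I\in\mathcal I$, it lies
on $Y_I$ at distance greater than $2P$ from both endpoints of $I$.
By~\eqref{eq:line} and Lemma~\ref{lem:overlap}, such a vertex lies on no
other line of $T$, has degree two in $T$, and is not an endpoint of $U$. The
distance between two vertices of $Y_I$ that are not ordinary is either at
most $4P$ or within $4P$ of $|I|$. So, by~\eqref{eq:lambda}, each orbit on
$Y_I$ contains at most one vertex that is not ordinary.

It follows that a class of identified vertices is either a single orbit of
ordinary vertices, or consists of one vertex $z$ that is not ordinary
together with its orbits on the lines through $z$. In the first case, let
$z$ be any member of the class. In both cases, every edge at a vertex of the
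class is identified with an edge at $z$ that reads the same letter. Since
$T$ is folded, so is the quotient.

The endpoints of $U$ are not ordinary, and therefore remain distinct. If the
first step of $U$ lies in no member of $\mathcal I$, then,
by~\eqref{eq:line}, the initial vertex of $U$ lies on none of the lines, and
it has degree one in the quotient. The same applies to the last step.
\end{proof}

\section{Aperiodic subwords}

A run is \emph{long} if its length is at least $K$. The \emph{blocks} are
the intervals $\{(j-1)L+1,\dots,jL\}$ with $1\le j\le\ell/L$. For
$0\le i<\ell/P$, set
\begin{align*}
Q_i&=\{iP+1,\dots,iP+P\},\\
W_i&=\{iP+1,\dots,iP+\Lambda\},\\
W_i^+&=\{iP+1-\Lambda,\dots,iP+2\Lambda\}.
\end{align*}
We call the sets $Q_i$ \emph{cells}. Each block is a union of cells.

The cell $Q_i$ is \emph{rough} if $W_i$ is not contained in a run. It is
\emph{admissible} if, in addition, $W_i^+$ is contained in a block and has
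no step in a long run. If $Q_i$ is admissible, then $W_i$ is an interval of
steps that is not periodic. A block is \emph{rich} if it contains at least
$3k$ admissible cells.

\begin{lemma}\label{lem:passages}
There are a folded graph $\Delta$ with $O(\ell^{8/9}\log^3\ell)$ vertices
and an interval in each rich block, called its \emph{passage}, with the
following properties.
\begin{enumerate}
\item[(a)] The two steps adjacent to a passage lie in its block and belong
to no long run.
\item[(b)] A passage has length greater than $P$ and contains all but at
most $2k$ of the admissible cells of its block.
\item[(c)] The label of each passage is read along a path in $\Delta$. The
endpoints of all these paths are pairwise distinct vertices of degree one.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a rich block. Let $A$ be the union of the cells $Q_{i+h}$, where
$Q_i$ ranges over the first $k$ admissible cells of the block. Let $B$ be
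the union of the cells $Q_{j-1}$, where $Q_j$ ranges over the last $k$
admissible cells. Then $A$ and $B$ are subsets of the block of size $K$.
For the indices just described we have $j-i>k\ge h+1$, so every step of $A$
precedes every step of $B$.

For $a\in A$ and $b\in B$, define reduced words of length $2\Lambda$ by
\[
y^-(a)=(s_{a-2\Lambda+1}\cdots s_a)^{-1},
\qquad
y^+(b)=s_b\cdots s_{b+2\Lambda-1}.
\]
If $a\in Q_{i+h}$, then the steps that spell $y^-(a)$ include $W_i$, and
$a-2\Lambda\in W_i^+$. If $b\in Q_{j-1}$, then the steps that spell $y^+(b)$
include $W_j$, and $b+2\Lambda\in W_j^+$. Consequently, every interval
\begin{equation}\label{eq:passage}
\{a-2\Lambda+1,\dots,b+2\Lambda-1\},\qquad a\in A,\quad b\in B,
\end{equation}
has properties (a) and (b).

Suppose that $y^+(b)=y^+(b')$ for two steps $b<b'$ in the same cell
$Q_{j-1}$. Then the interval $\{b,\dots,b'+2\Lambda-1\}$ has period
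$b'-b<P$. This is impossible, since it contains $W_j$. The same argument
applies to $y^-$. Hence, for every word $y$,
\begin{equation}\label{eq:rare}
|\{a\in A:y^-(a)=y\}|\le k,
\qquad
|\{b\in B:y^+(b)=y\}|\le k.
\end{equation}

Apply Lemma~\ref{lem:good} to the label of each rich block and its sets
$A,B$, numbering the steps from the beginning of the block. By averaging,
for any collection of rich blocks there is a marked Schreier graph on
$300L^2$ vertices that has at least $25K^2$ good vertices for each of at
least half of these blocks. Repeat this with the remaining blocks, and take
the disjoint union of the graphs obtained. We get a marked Schreier graph
$\Gamma$ with at most
\[
300L^2(\log_2\ell+1)=O(\ell^{8/9}\log^3\ell)
\]
vertices, in which every rich block has at least $25K^2$ good vertices.

Let $v$ be good for a rich block, and let $a\in A$ and $b\in B$ be the steps
at which its path crosses marked edges. Let $z^-$ be the vertex reached just
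after step $a$, and let $z^+$ be the vertex reached just before step $b$. We
call the pairs
\[
\bigl(z^-,y^-(a)\bigr),\qquad\bigl(z^+,y^+(b)\bigr)
\]
the \emph{ports} of $v$ for this block. They are distinct, since their first
letters, read from $z^-$ and $z^+$ in $\Gamma$, cross distinct edges.

We choose a good vertex for each rich block in turn, so that all the
resulting ports are distinct. Let $(z,y)$ be a port chosen earlier.
By~\eqref{eq:rare}, there are at most $k$ steps $b\in B$ with $y^+(b)=y$.
For each of them, by Lemma~\ref{lem:count}, only one starting vertex gives a
path that is at $z$ just before step $b$. The same holds for the steps
$a\in A$ with $y^-(a)=y$. Thus $(z,y)$ excludes at most $2k$ vertices. There
are at most $2\ell/L$ earlier ports, so the number of excluded vertices is
at most
\[
\frac{4k\ell}{L}=\frac{4\ell}{q^3}\le4q^6<25K^2.
\]
A suitable good vertex therefore exists. Define the passage of the block to
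be the interval~\eqref{eq:passage} for the corresponding $a$ and $b$.

Delete the marked edges of $\Gamma$. At each vertex $z$, attach the prefix
tree of the words $y$ for which $(z,y)$ is a chosen port. Its root is $z$,
its other vertices are the nonempty prefixes of these words, and each
nonempty prefix is reached from the preceding one by reading its last
letter. Call the resulting graph $\Delta$. The words $y$ are reduced, and
the edge of $\Gamma$ that reads the first letter of $y$ from $z$ has been
deleted. Hence $\Delta$ is folded. We have added at most $4\Lambda\ell/L$
vertices, so $\Delta$ has the required size.

All the words $y$ have the same length, so distinct ports end at distinct
vertices of degree one. The label of a passage is read from the end of its
first port to $z^-$, then along the unmarked edges crossed at steps
$a+1,\dots,b-1$, and then from $z^+$ to the end of its second port. This
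proves (c).
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Retracting $F$ onto the subgroup generated by the letters of $w$ and taking
preimages, we may assume that $F$ has finite rank. Lemma~\ref{lem:hall},
applied to a simple path, gives a subgroup of index at most $\ell+1$. So we
may also assume that $\ell\ge2^{18}$, and use the notation of the preceding
sections.

Take the graph $\Delta$ and the passages from Lemma~\ref{lem:passages}. The
steps outside the passages form at most $\ell/L+1$ intervals, which we call
\emph{gaps}. By property (a), there is a nonempty gap before the first
passage, after the last, and between any two consecutive passages.

For a gap $U$, let $\mathcal I_U$ be the set of runs that are contained in
$U$ and contain no step adjacent to a passage. Apply Lemma~\ref{lem:wind} to
$U$ and $\mathcal I_U$, and call the resulting graph $\Theta_U$. If an
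endpoint of $U$ is also an endpoint of a passage, then its image in
$\Theta_U$ has degree one. Identify this image with the corresponding vertex
of degree one in $\Delta$, and do so for all gaps.

Each identification creates a vertex of degree two at which two consecutive
letters of $w$ meet. Since $w$ is reduced, the resulting graph $\Theta$ is
folded. It contains a path labeled by $w$. If there is no passage, the
endpoints of this path are distinct by Lemma~\ref{lem:wind}. Otherwise they
lie in different graphs $\Theta_U$ and take part in no identification, so
they are again distinct. By Lemma~\ref{lem:hall}, it suffices to bound the
total number of vertices of the graphs $\Theta_U$.

Let $r_U$ be the number of rough cells that meet $U$. A run that has a step
in $U$ but does not belong to $\mathcal I_U$ contains a step of $U$ adjacent
to a passage. By Lemma~\ref{lem:overlap} there are at most four such runs,
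and by property (a) none of them is long. A step that belongs to no run lies
in a rough cell. Hence at most $4K+Pr_U$ steps of $U$ lie in no member of
$\mathcal I_U$.

Next, let $I\in\mathcal I_U$. Take its last $\Lambda-1$ steps, and discard
the first $2P$ and the last $2P$ of these. The remaining interval contains
at least $h-6\ge h/2$ cells. By Lemma~\ref{lem:overlap}, such a cell $Q_i$
meets no other run. Since $W_i$ extends beyond $I$, the cell is rough. Thus
$\Lambda|\mathcal I_U|\le2Pr_U$, and Lemma~\ref{lem:wind} gives
\begin{equation}\label{eq:gap}
|V(\Theta_U)|\le4K+1+3Pr_U.
\end{equation}

By property (b), no cell meets two gaps, and at most $3k$ admissible cells
of each block meet a gap. This accounts for at most $3k\ell/L$ cells.

Now let $Q_i$ be rough but not admissible. Then either $Q_i$ lies beyond the
last block, or $W_i^+$ contains the first or last step of a block or of a
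long run. At most $L/P$ cells lie beyond the last block. By
Lemma~\ref{lem:overlap}, there are at most $2\ell/K$ long runs. Each step
lies in $W_i^+$ for at most $3h$ indices $i$. Therefore,
by~\eqref{eq:parameters},
\[
P\sum_Ur_U
\le\frac{3K\ell}{L}+L+3\Lambda\Bigl(\frac{2\ell}{L}+\frac{4\ell}{K}\Bigr)
\le L+\frac{21\ell}{q}.
\]
Together with~\eqref{eq:gap}, this yields
\[
\sum_U|V(\Theta_U)|
\le(4K+1)\Bigl(\frac{\ell}{L}+1\Bigr)+3L+\frac{63\ell}{q}
=O(\ell^{8/9}).
\]
So $\Theta$ has $O(\ell^{8/9}\log^3\ell)$ vertices, which proves the first
assertion.

Finally, let $w$ be a law of $S_n$ of length $\ell$, where $n\ge2$. Then
$\ell\ge2$, and $w$ belongs to every subgroup of index at most $n$. Hence
$n<C\ell^{8/9}\log^3\ell$. Either $\ell\ge n^2$, or $\log\ell\le2\log n$ and
\[
\ell>\Bigl(\frac{n}{8C\log^3n}\Bigr)^{9/8}.
\]
In both cases the second assertion follows.
\end{proof}

\begin{remark}
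The runs need their separate treatment. If a path labeled by $x^\ell$ in a
folded graph starts at a vertex of degree one, then it is simple, and the
graph has more than $\ell$ vertices. Thus a power cannot be routed through a
small graph in the manner of Lemma~\ref{lem:passages}.

We do not expect the exponent $9/8$ to be optimal. The theorem does not
decide whether $S_n$ has laws of length polynomial in $n$.
\end{remark}

\end{document}
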